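\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\sumstar}{\sideset{}{^{*}}\sum}
\newcommand{\mods}[1]{\,(\mathrm{mod}\,#1)}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Non-vanishing without exceptional characters]{Non-vanishing of seven twelfths of Dirichlet $L$-functions without exceptional characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\v{C}ech and Matom\"aki showed that an exceptional character would force almost all Dirichlet $L$-functions of certain moduli to be non-zero at the central point. We study what can be said without such a hypothesis. We prove that $L(1/2,\chi)\neq 0$ for at least $7/12-o(1)$ of the primitive characters of conductor at most $Q$, by using a mollifier of length $Q^{7/5-\varepsilon}$.
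\end{abstract}

\maketitle

\section{Introduction}

The central value of an $L$-function is expected to vanish only for an arithmetic reason. For Dirichlet $L$-functions no such reason is known. The conjecture that $L(1/2,\chi)\neq0$ for every $\chi$ goes back, for real characters, to Chowla~\cite{Ch}.

For a single large modulus, a positive proportion of non-vanishing is due to Balasubramanian and Murty~\cite{BM}, and the proportion $1/3-\varepsilon$ to Iwaniec and Sarnak~\cite{IS}. This has been raised to $5/13-\varepsilon$ for prime moduli by Khan, Mili\'cevi\'c and Ngo~\cite{KMN}, and to $3/8-\varepsilon$ for general moduli by Durkan and Pearce-Crump~\cite{DP}. With an average over the modulus one reaches $1/2-\varepsilon$; see~\cite{IS,Pr,CM2}, and note the correction to~\cite{Pr} recorded in~\cite{CM2}. Assuming the generalized Riemann hypothesis, Drappeau, Pratt and Radziwi\l\l~\cite{DPR} obtained $0.511$ in the averaged family.

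Much more follows from an exceptional character. Building on work of Bui, Pratt and Zaharescu~\cite{BPZ}, \v{C}ech and Matom\"aki~\cite{CM} obtained the proportion $1-o(1)$ for primes $q\in[D^{300},D^{O(1)}]$, provided that a real primitive character $\psi \mods D$ satisfies $L(1,\psi)\ll(\log D)^{-25-\varepsilon}$. However, OpenAI~\cite{OAI} has recently proved, with a formal verification in Lean, that
\begin{equation}\label{eq:qRH}
\text{no Dirichlet $L$-function has a zero with } \Re s>7/8.
\end{equation}
In particular $L(1,\psi)\gg1/\log D$ (see also~\cite{OAI2,Ba}), so the hypothesis of~\cite{CM} fails for all large $D$. The problem that remains is to get past one half without any hypothesis. We prove the following.

\begin{cor}\label{cor:main}
As $Q\to\infty$, we have
\[
\sum_{q\le Q}\bigl|\{\chi \mods q \text{ primitive}\colon L(1/2,\chi)\ne0\}\bigr|\ \ge\ \Bigl(\frac7{12}-o(1)\Bigr)\sum_{q\le Q}\varphi^*(q),
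\]
where $\varphi^*(q)$ is the number of primitive characters modulo $q$.
\end{cor}

\begin{remark}
One would like to have the full conclusion of~\cite{CM} unconditionally. We fall short of this in two ways: the proportion is not $1-o(1)$, and the average over $q$ is essential. The proof uses~\eqref{eq:qRH}, including the value $7/8$.
\end{remark}

Corollary~\ref{cor:main} comes with a lower bound for the central values. By a \emph{weight} we mean a smooth function supported in $[1/2,2]$ whose $j$th derivative is $O_j(1)$ for every $j\ge0$. Given a weight $W$, we write
\[
\langle F\rangle:=\sum_q W(q/Q)\sumstar_{\chi\mods q}F(\chi).
\]
A star restricts a sum to primitive characters or to reduced residues.

\begin{theorem}\label{thm:main}
Let $0<\vartheta<7/5$ be fixed and let $W\ge0$ be a fixed non-zero weight. Then, for large $Q$ and any $\delta>0$,
\[
\frac{1}{\langle 1\rangle}\Bigl\langle \one_{|L(1/2,\chi)|\ge\delta(\log Q)^{-1/2}}\Bigr\rangle\ \ge\ \frac{\vartheta}{1+\vartheta}-O\Bigl(\delta+\frac1{(\log Q)^{1/2}}\Bigr).
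\]
\end{theorem}

To deduce Corollary~\ref{cor:main}, approximate $\one_{(0,1]}$ from below by a finite sum of dilated weights, and let $\delta\to0$ and $\vartheta\to7/5$.

We fix some notation. Throughout, $\sigma\in(0,1/100)$ is fixed and $\eta>0$ is sufficiently small in terms of $\sigma$. The letter $\kappa$ denotes a positive constant depending at most on $\sigma$ and $\eta$, and $\varepsilon>0$ is arbitrarily small; both may change from line to line. A quantity is \emph{negligible} if it is $O_A(Q^{-A})$ for all $A$. For a finitely supported sequence $b$ we put $b(\chi)=\sum b_n\chi(n)$ and $\widehat b(x)=\sum b_ne(nx)$, and $\|b\|$ is its $\ell^2$-norm. We call $b$ \emph{admissible of length $X$} if it is supported on $0<|n|\le X$ and $b_n\ll Q^\varepsilon|n|^{-1/2}$. For weights $u,v$ we write
\[
\cM(\chi)=\sum_m\frac{\mu(m)\chi(m)}{\sqrt m}u\Bigl(\frac mM\Bigr),\qquad \cN(\chi)=\sum_n\frac{\chi(n)}{\sqrt n}v\Bigl(\frac nN\Bigr),
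\]
and $\cH$ is defined like $\cN$, with length $H$. Finally $\varepsilon(\chi)=\tau(\chi)/\sqrt q$ is the normalized Gauss sum.

The proof rests on two propositions. The first is a variant of the asymptotic large sieve of Conrey, Iwaniec and Soundararajan~\cite{CIS} in which the M\"obius variable may be longer than $Q$.

\begin{prop}\label{prop:A}
Let $M\le Q^{7/5-\sigma}$ and $N\le Q^{0.51}$, and write $\cM(\chi)\cN(\chi)=\sum a_n\chi(n)$. If $b$ is admissible of length $Q^{2-\eta}$, then
\[
\bigl\langle \cM(\chi)\cN(\chi)\overline{b(\chi)}\bigr\rangle=\sum_qW(q/Q)\varphi^*(q)\sum_{(n,q)=1}a_n\overline{b_n}+O(Q^{2-\kappa}).
\]
\end{prop}

As in~\cite{CM}, the other ingredient is the oscillation of the root number. We need it to persist against three Dirichlet polynomials whose total length may exceed $Q^3$.

\begin{prop}\label{prop:B}
Let $M\le Q^{7/5-\sigma}$ and $1\le H\le MQ^{2\eta-1}$. Assume that either $H=1$ or $H\ge Q^{3/10}$. If $b$ is admissible of length $Q^{2-\sigma/2}$, then
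\[
\bigl\langle \varepsilon(\chi)\cM(\chi)\cH(\overline\chi)\overline{b(\chi)}\bigr\rangle\ll Q^{2-\kappa}.
\]
\end{prop}

\begin{remark}
The case $H=1$ alone would give Theorem~\ref{thm:main} for $\vartheta<4/3$. Beyond $4/3$ the polynomial $\cH$ can no longer be absorbed into $b$. We then transfer the problem to characters of conductor about $(M/Q)^2$, where it becomes the mixed large values estimate of Lemma~\ref{lem:mixed}.
\end{remark}

\section{The mollifier of Iwaniec and Sarnak}

Let $y=Q^\vartheta$. We use a smoothed form of the mollifier of~\cite{IS}, namely
\[
\Psi(\chi):=\sum_{m\ge1}\frac{\mu(m)\chi(m)}{\sqrt m}\varpi\Bigl(\frac my\Bigr),\qquad \varpi(x):=\frac1{2\pi i\log y}\int_{(1)}x^{-z}e^{z^2}\frac{dz}{z^2}.
\]
Here $\varpi(1/y)-1$ is negligible, and $x^j\varpi^{(j)}(x)\ll_{j,A}(1+x)^{-A}$ for $x\ge1/(2y)$. For $\vartheta<7/5$ we shall show that
\begin{equation}\label{eq:moments}
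\begin{aligned}
\langle L(1/2,\chi)\Psi(\chi)\rangle&=\bigl(1+O(Q^{-\kappa})\bigr)\langle1\rangle,\\
\langle |L(1/2,\chi)\Psi(\chi)|^2\rangle&=\Bigl(1+\frac1\vartheta+O\bigl((\log Q)^{-1/2}\bigr)\Bigr)\langle1\rangle .
\end{aligned}
\end{equation}
The main terms are those found in~\cite{IS} for $\vartheta<1/2$. In this section we check that their calculation does not depend on the size of $\vartheta$.

For primitive $\chi$ with $\chi(-1)=(-1)^{\mathfrak a}$, $\mathfrak a\in\{0,1\}$, the approximate functional equation reads
\begin{equation}\label{eq:afe}
|L(1/2,\chi)|^2=2\sum_{n_1,n_2\ge1}\frac{\chi(n_1)\overline\chi(n_2)}{\sqrt{n_1n_2}}V_{\mathfrak a}\Bigl(\frac{n_1n_2}{q}\Bigr),\quad V_{\mathfrak a}(x)=\frac1{2\pi i}\int_{(1)}\frac{\Gamma(\frac14+\frac{\mathfrak a+s}2)^2}{\Gamma(\frac14+\frac{\mathfrak a}2)^2}\frac{ds}{(\pi x)^{s}s}.
\end{equation}
The diagonal terms of the second moment are therefore
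\[
\mathcal D_{\mathfrak a}(q)=2\sum_{\substack{m_1n_1=m_2n_2\\(m_1n_1,q)=1}}\frac{\mu(m_1)\mu(m_2)}{m_1n_1}\varpi\Bigl(\frac{m_1}y\Bigr)\varpi\Bigl(\frac{m_2}y\Bigr)V_{\mathfrak a}\Bigl(\frac{n_1n_2}q\Bigr).
\]
Insert the integrals defining $\varpi$ and $V_{\mathfrak a}$. The resulting Dirichlet series is
\[
\frac{\zeta(1+2s)\zeta(1+z_1+z_2)}{\zeta(1+s+z_1)\zeta(1+s+z_2)}
\]
times an Euler product. This product equals $1$ at the origin, and it is $\ll g(q):=\prod_{p\mid q}(1+p^{-1/2})$ when all real parts lie in $[-1/20,1/20]$. Hence
\[
\mathcal D_{\mathfrak a}(q)=\frac1{(2\pi i)^3\log^2y}\iiint q^sy^{z_1+z_2}\frac{(s+z_1)(s+z_2)}{s^2z_1^2z_2^2(z_1+z_2)}E(s,z_1,z_2)\,ds\,dz_1dz_2,
\]
where all three lines have real part $1/\log Q$. In the same region $E$ is holomorphic and is bounded by $g(q)$ times a rapidly decaying function, and $E(0,0,0)=1$. Moving $s$ to real part $-1/20$ leaves, up to $O(Q^{-1/30})$,
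\[
\frac1{(2\pi i)^2\log^2y}\iint y^{z_1+z_2}\Bigl(\frac{E\log q+\partial_sE}{z_1z_2(z_1+z_2)}+\frac{E}{z_1^2z_2^2}\Bigr)\Big|_{s=0}dz_1dz_2.
\]
We have $\partial_sE\ll g(q)$ and $E=1+O(g(q)(|z_1|+|z_2|)^{1/2})$. Bounding these error terms in absolute value, we get
\begin{equation}\label{eq:diag}
\mathcal D_{\mathfrak a}(q)=1+\frac{\log q}{\log y}+O\bigl(g(q)(\log Q)^{-1/2}\bigr).
\end{equation}
Note that $g(q)$ is bounded on average.

\section{Proof of Theorem~\ref{thm:main} assuming Propositions~\ref{prop:A} and~\ref{prop:B}}

The large sieve gives $\langle|\Psi|^2\rangle\ll Q^2\log Q$. So the characters with $|L(1/2,\chi)|<\delta(\log Q)^{-1/2}$ contribute $O(\delta Q^2)$ to the first moment. By the Cauchy--Schwarz inequality, Theorem~\ref{thm:main} follows from~\eqref{eq:moments}.

Choose $\sigma$ with $\vartheta<7/5-\sigma$. In the second moment we detect the parity by $(1\pm\chi(-1))/2$, apply~\eqref{eq:afe}, and insert smooth dyadic partitions of unity. After dropping negligible terms, we separate $q,n_1,n_2$ by the integral for $V_{\mathfrak a}$ on $\Re s=1/\log Q$. This is harmless, since our estimates are linear in each weight and involve only finitely many of its derivatives. In view of~\eqref{eq:diag}, it suffices to show that
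\begin{equation}\label{eq:block}
\bigl\langle\chi(\pm1)\cM_1\cN_1\overline{\cM_2\cN_2}\bigr\rangle,\qquad M_1,M_2\le Q^{7/5-\sigma},\quad N_1N_2\le Q^{1+\eta},
\end{equation}
equals the contribution of the terms $\pm m_1n_1=m_2n_2$, up to $O(Q^{2-\kappa})$.

By symmetry assume that $N_1\ge N_2$, so that $N_2\le Q^{0.51}$ and $M_2N_2\le Q^{1.91}$. If $4M_1N_1\le Q^{2-\eta}$, the claim is Proposition~\ref{prop:A}. Otherwise there are no diagonal terms, and we apply Poisson summation:
\begin{equation}\label{eq:poisson}
\cN_1(\chi)=\varepsilon(\chi)\sum_{h\ne0}\frac{\overline\chi(h)}{\sqrt{|h|}}v^*\Bigl(\frac{hN_1}q\Bigr),\qquad v^*(z)=|z|^{1/2}\int v(x)e(-xz)\frac{dx}{\sqrt x}.
\end{equation}
Split $\pm h$ dyadically and separate $h$ from $q$ by Mellin inversion. We are left with sums
\[
\bigl\langle\varepsilon(\chi)\chi(\pm1)\cM_1(\chi)\cH(\overline\chi)\overline{\cM_2(\chi)\cN_2(\chi)}\bigr\rangle,\qquad 1\le H\le Q^{1+\eta/2}/N_1\le M_1Q^{2\eta-1},
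\]
each with a coefficient $\ll\min\{1,(HN_1/Q)^{1/2}\}$. Such a sum is $\ll Q^{2+\varepsilon}$ by the large sieve, so we may assume that $HN_1\ge Q^{1-\eta}$. Then $N_2\le HQ^{2\eta}$.

If $H\ge Q^{3/10}$, Proposition~\ref{prop:B} applies directly. If $H<Q^{3/10}$, then $HM_2N_2\le Q^{2-\sigma+2\eta}$, so we can absorb $\cH$ into $b$ and use the case $H=1$. This proves the claim about~\eqref{eq:block}.

For the first moment, write $L(1/2,\chi)$ as a sum of dyadic pieces $\cN_1(\chi)$. Those with $N_1>Q^{1+\eta}$ are negligible by~\eqref{eq:poisson}. The others are covered by~\eqref{eq:block} with $M_2=N_2=1$, where the only diagonal term is $m_1=n_1=1$. This proves~\eqref{eq:moments}.

\section{Large values of M\"obius sums}

In this section all parameters are at most $Q^{O(1)}$. Let $\cF(R)$ be the set of pairs $(\xi,t)$, where $\xi$ is a primitive character of some conductor $f$ and $f(1+|t|)\le R$. A subset is \emph{well-spaced} if $|t-t'|\ge1$ for distinct points with the same character. We write $\int_{\cF(R)}$ for the sum over $\xi$ of the integral over $t$.

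Let $A(\xi,t)=\sum_{n\le N}c_n\xi(n)n^{-it}$ with $\|c\|\le1$, and let $\cE\subset\cF(R)$ be well-spaced. The hybrid large sieve and Huxley's large values theorem (see~\cite{Hu} and~\cite[Chapter 9]{IK}), applied to dyadic ranges of $f$, give
\begin{equation}\label{eq:LS}
\sum_{\cE}|A|^2\ll Q^\varepsilon(R^2+N),\qquad |\{(\xi,t)\in\cE\colon|A|\ge V\}|\ll Q^\varepsilon\Bigl(\frac N{V^2}+\frac{R^2N}{V^6}\Bigr).
\end{equation}
The first bound also holds for $\int_{\cF(R)}|A|^2$.

We write $\cM(\xi,t)$ and $\cN(\xi,t)$ for the sums $\cM(\xi)$ and $\cN(\xi)$ twisted by $m^{-it}$ and $n^{-it}$. In them we allow the variable to be restricted to integers coprime to a given number. By~\eqref{eq:qRH} we have $1/L(s,\xi)\ll(f|s|)^\varepsilon$ for $\Re s\ge7/8+\varepsilon$, and so
\begin{equation}\label{eq:point}
|\cM(\xi,t)|^2\ll M^{3/4}Q^\varepsilon.
\end{equation}
By Mellin inversion, $\cN(\xi,t)$ is an average of values of $L(s,\xi)$ on the critical line, plus a polar term if $\xi=1$. Hence the approximate functional equation gives, for $(\xi,t)\in\cF(R)$ with $\xi\ne1$ or $|t|>Q^\varepsilon$,
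\begin{equation}\label{eq:reflect}
\cN(\xi,t)\ll Q^\varepsilon+Q^\varepsilon\int_{|t'-t|\le Q^\varepsilon}\Bigl|\sum_{n\le R^{1/2}Q^\varepsilon}\frac{\xi(n)}{n^{1/2+\varepsilon+it'}}\Bigr|\,dt'.
\end{equation}

The next lemma is essentially the argument behind Heath-Brown's density exponent $20/9$ in~\cite{HB1}. In it and in its applications, inequalities between exponents are understood up to $O(\varepsilon)$.

\begin{lemma}\label{lem:detect}
Let $F,MN\ge Q^{1/200}$ and $0\le\nu\le1$. Suppose that $|\cM\cN|^2\ge(MN)^{1-\nu}$ on a well-spaced set $\cE\subset\cF(F)$ of size $F^J$. Then either $J=0$, or there are $a\in[1/4,1/2]$ and a polynomial $A$, of length $\ll F^aQ^\varepsilon$ and with coefficients of norm $\le1$, such that
\[
\max_{|t'-t|\le Q^\varepsilon}|A(\xi,t')|^2\gg F^{a(1-\nu)}Q^{-\varepsilon}
\]
for $\gg F^JQ^{-\varepsilon}$ points of $\cE$. In the latter case, for every positive multiple $\ell\le3$ of $a$,
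\begin{equation}\label{eq:J}
J\le\max\bigl\{\ell\nu,\ \min\{2-\ell(1-\nu),\,2-\ell(2-3\nu)\}\bigr\}.
\end{equation}
In either case $J\le20\nu/9$.
\end{lemma}

\begin{proof}
Discard the $O(Q^\varepsilon)$ points with $\xi=1$ and $t\ll Q^\varepsilon$. Let $\mu_z$ be the restriction of $\mu$ to $[1,z]$, where $z=F^{1/2}$. Heath-Brown's identity~\cite{HB2} states that
\[
\mu=\sum_{j=1}^k(-1)^{j-1}\binom kj\mu_z^{*j}*1^{*(j-1)}\quad\text{on }[1,z^k].
\]
Apply it with $k=O(1)$, split the variables dyadically, and separate them by Mellin inversion. At each point of $\cE$, one of $O(Q^\varepsilon)$ products of $O(1)$ polynomials, of total length $\asymp MN$, then has square $\gg(MN)^{1-\nu}Q^{-\varepsilon}$, after shifts of $t$ by at most $Q^\varepsilon$.

Bounding the factors shorter than $Q^\varepsilon$ trivially, we find a factor of length $L\ge Q^\varepsilon$ whose square is $\ge L^{1-\nu-O(\varepsilon)}$. If $L\ll F^{1/2}$, we take $A$ to be a normalized power of it. Otherwise the factor is of the form $\cN$, and~\eqref{eq:reflect} supplies $A$ with $a=1/2$. The pigeonhole principle gives the first claim, and~\eqref{eq:J} follows from~\eqref{eq:LS} applied to $A^{\ell/a}$.

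Some multiple $\ell$ of $a$ lies in $[16/9,20/9]$; if $a>4/9$, take $4a$. Hence
\[
J\le\max\bigl\{\tfrac{20}9\nu,\ \min\{\tfrac29+\tfrac{16}9\nu,\ \tfrac{16}3\nu-\tfrac{14}9\}\bigr\}=\tfrac{20}9\nu.\qedhere
\]
\end{proof}

Our first application shows that M\"obius sums have little mass on the major arcs.

\begin{lemma}\label{lem:major}
Let $Q^{1/2}\le Z\le Q$ and $N\le Z^{0.55}$. Assume that $MN\le Z^{1.81}$ or $M\le Z^{1.4}$. Let $a_n$ be the coefficients of $\cM\cN$, and let $\mathfrak M$ be the set of $x\in[0,1]$ such that $\|dx\|\le1/Z$ for some $d\le MN/Z$. Then $\int_{\mathfrak M}|\widehat a|^2\ll Q^{-\kappa_0}$ for an absolute constant $\kappa_0>0$.
\end{lemma}

\begin{proof}
Put $X=MN$. Sort the terms of $\widehat a(r/d+\beta)$ by $(n,d)$, expand into multiplicative characters, and remove the coprimality conditions by M\"obius inversion. The Gauss sum of a character of conductor $f$ has modulus at most $\sqrt f$, so
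\[
\sumstar_{r\mods d}\Bigl|\widehat a\Bigl(\frac rd+\beta\Bigr)\Bigr|^2\ll Q^\varepsilon\sum_{lfk=d}\frac lk\ \sumstar_{\xi\mods f}\Bigl|\sum_na_{ln}\xi(n)e(ln\beta)\Bigr|^2.
\]
For $c_n$ supported on $n\asymp X'$ and $T\ge1$ we have, up to a negligible error,
\[
\int_{|\beta|\le T/X'}\Bigl|\sum c_ne(n\beta)\Bigr|^2d\beta\ll\frac1{X'}\int_{|t|\le TQ^\varepsilon}\Bigl|\sum c_nn^{-it}\Bigr|^2dt.
\]
Indeed, the first sum is obtained from the second by the kernel $\int\phi(x)e(\beta X'x)x^{it-1}dx$, where $\phi$ is a smooth cutoff. In the variables $\beta X'$ and $t$ this kernel is bounded on $L^2$ by Plancherel's theorem, and it decays rapidly for $|t|>TQ^\varepsilon$.

If $l\mid mn$, write $l=l_1l_2$ with $l_1=(l,m)$, so that $l_2\mid n$. This expresses $\sqrt l\sum_na_{ln}\xi(n)n^{-it}$ as a sum of $O(Q^\varepsilon)$ products $\pm\cM'\cN'$ with lengths $M'=M/l_1$ and $N'=N/l_2$. Therefore
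\[
\int_{\mathfrak M}|\widehat a|^2\ll Q^{-1}+Q^\varepsilon\max\frac1{X'}\int_{\cF(R)}|\cM'\cN'|^2,\qquad X'=M'N'\ge Z,\quad R=Q^\varepsilon X'/Z.
\]
Note that $M'\ge Z^{0.45}$.

Suppose first that $X'\le Z^{1.81}$, so that $R\le F:=X'^{\,0.448}$. The points with $|\cM'\cN'|\le1$ contribute $\ll F^2$ to the integral. By Lemma~\ref{lem:detect}, those with $|\cM'\cN'|^2\asymp X'^{\,1-\nu}$ contribute
\[
\ll Q^\varepsilon F^{20\nu/9}X'^{\,1-\nu}\ll Q^\varepsilon X'^{\,1-\nu/250}.
\]
Since $\nu\ge1/20$ by~\eqref{eq:point}, this suffices.

Suppose next that $X'>Z^{1.81}$. Then $M'\le Z^{1.4}$ and $N'>Z^{0.41}$. Hence $R\le N'^2Z^{-0.009}$ and $R^2\le X'Z^{-0.04}$. We use~\eqref{eq:point} when $\xi=1$ and $|t|\le Q^\varepsilon$, and~\eqref{eq:reflect} with the large sieve elsewhere. This bounds the integral by $Q^\varepsilon(M'^{3/4}N'+R^2+M'R^{1/2})$, which also suffices.
\end{proof}

The second application is what allows us to take $\vartheta>4/3$.

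\begin{lemma}\label{lem:mixed}
Let $Q^{1/2}\le P\le Q$, $M\le P^{7/5}$, $1\le F\le P^{4/5}$ and $j\ge1$. Let $w$ be supported on $0<|n|\le L:=jFP^{1/10}$. Then, for any real $t$,
\[
\sum_{\xi\colon(\xi,t)\in\cF(F)}|\cM(\xi,t)|^2|w(\xi)|\ll Q^\varepsilon j^{1/2}\bigl(PF+MP^{1/5}\bigr)\|w\|.
\]
\end{lemma}

\begin{proof}
Let $\|w\|=1$. The large sieve gives $\sum_\xi|w(\xi)|\ll j^{1/2}FP^{4/5}$. This handles the case $M\le P^{1/10}$, and also the terms with $|\cM|\le1$. The case $F\le P^{1/100}$ follows from~\eqref{eq:point} and $w(\xi)\ll L^{1/2}$.

By dyadic splitting and~\eqref{eq:point}, it remains to treat a set of $F^J$ characters on which $|w|$ is constant up to a factor $2$ and $M^{1-\nu}\le|\cM|^2\ll M^{1-\nu}Q^\varepsilon$, where $1/4\le\nu\le1$. Write the sum of $|w|^2$ over this set as $LF^{J'}$. The set contributes
\[
\ll Q^\varepsilon M^{1-\nu}\bigl(LF^{J+J'}\bigr)^{1/2}.
\]
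Put $P^{1/10}=F^\tau$, so that $\tau\ge1/8$. We have
\[
\frac{M^{1-\nu}}{PF+MP^{1/5}}\le\frac{\min\{P^{7/5},P^{4/5}F\}^{1-\nu}}{PF}.
\]
So it is enough to show that $J+J'\le1+19\tau-2(1-\nu)\min\{14\tau,8\tau+1\}$. The right-hand side is linear for $1/8\le\tau\le1/6$ and increasing afterwards. Thus we need only
\begin{equation}\label{eq:goal}
J+J'\le\min\bigl\{\tfrac72\nu-\tfrac18,\ \tfrac{14}3\nu-\tfrac12\bigr\}.
\end{equation}

The large sieve for $w^2$ gives $J'\le J/2$. Hence~\eqref{eq:goal} follows from
\begin{equation}\label{eq:goal2}
J\le\min\bigl\{\tfrac73\nu-\tfrac1{12},\ \tfrac{28}9\nu-\tfrac13\bigr\}.
\end{equation}
This holds if $J=0$. Otherwise let $a$ and $A$ be as in Lemma~\ref{lem:detect}, and let $\ell$ run over multiples of $a$. Since $L\ge F^{9/8}$, the large sieve for $wA^{\ell/a}$ gives
\begin{equation}\label{eq:Jprime}
J'\le\ell\nu+\max\{0,\tfrac78-\ell\}.
\end{equation}
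Here the maximum over $t'$ is removed by the Sobolev inequality. We distinguish three cases.

\emph{Case 1: $1/4\le\nu\le3/10$.} Put $\ell_0=1/(1-\nu)$. Some $\ell$ lies in $[\ell_0,4\ell_0/3]$; if $a>\ell_0/3$, take $3a$. By~\eqref{eq:J}, $J\le4\nu/(3-3\nu)$. This function is convex and satisfies~\eqref{eq:goal2} at both endpoints.

\emph{Case 2: $3/10\le\nu\le3/7$.} Some $\ell$ lies in $[8/5,2]$; if $a>2/5$, take $4a$. Then $J\le\max\{2\nu,\frac{24}5\nu-\frac65\}=2\nu$, which gives~\eqref{eq:goal2}.

\emph{Case 3: $\nu\ge3/7$.} Now the minimum in~\eqref{eq:goal} and in~\eqref{eq:goal2} is the first term. If some $\ell$ lies in $[11/6,77/36]$, then
\[
J\le\max\bigl\{\tfrac{77}{36}\nu,\ \min\{\tfrac16+\tfrac{11}6\nu,\ \tfrac{11}2\nu-\tfrac53\}\bigr\}\le\tfrac73\nu-\tfrac1{12}.
\]
Such an $\ell$ exists if $a\le11/36$. Trying $6a$, $5a$ and $4a$ leaves only the following two ranges.

If $77/180<a<11/24$, we use~\eqref{eq:J} with $\ell=5a$ and~\eqref{eq:Jprime} with $\ell=2a$. This gives
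\[
J+J'+\tfrac18\le\tfrac72\nu-\tfrac72\nu(1-2a)+\max\{1-2a,\tfrac18\}\le\tfrac72\nu,
\]
because $\frac72\nu\ge\frac32$ and $1-2a\ge\frac1{12}$.

Finally let $77/216<a<11/30$. If $\nu\ge8/17$, we use $\ell=6a$ and $\ell=2a$ in the same way, and get
\[
J+J'+\tfrac18\le8a\nu+1-2a\le\tfrac{44}{15}\nu+\tfrac4{15}\le\tfrac72\nu.
\]
If $\nu<8/17$, then $\ell=5a\in[16/9,2]$ gives $J\le\max\{2\nu,\frac{16}3\nu-\frac{14}9\}\le\frac73\nu-\frac1{12}$.
\end{proof}

\section{Proof of Proposition~\ref{prop:A}}

We first pass from primitive characters to Farey fractions. For $(r,q)=1$ put
\[
b^*(r,q):=\frac1q\ \sumstar_{\chi\mods q}\tau(\overline\chi)\chi(r)b(\chi).
\]
Then, for any function $\phi$ on the reduced residues modulo $q$,
\begin{equation}\label{eq:pair}
\sumstar_{r\mods q}\phi(r)\overline{b^*(r,q)}=\frac1q\ \sumstar_{\chi\mods q}\chi(-1)\tau(\chi)\overline{b(\chi)}\sumstar_{r\mods q}\phi(r)\overline\chi(r).
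\end{equation}

\begin{lemma}\label{lem:prim}
Let $1\le K\le Q$. There are $O(K^3)$ pairs $(\lambda,\beta)$ with the following properties. Each $\beta$ is real. Each $\lambda(r,q)$ is bounded by $1$, is periodic in both variables modulo some $k\le K^2$, and is invariant under $r\mapsto r+q$. For every $b$ admissible of length $Q^2/K$,
\begin{equation}\label{eq:prim1}
\sum_{q\le2Q}\ \sumstar_{r\mods q}\Bigl|b^*(r,q)-\sum_{(\lambda,\beta)}\lambda(r,q)\widehat b\Bigl(\frac rq+\beta\Bigr)\Bigr|^2\ll\frac{Q^{2+\varepsilon}}K.
\end{equation}
Moreover, for $0<|n|\le Q^2$,
\begin{equation}\label{eq:prim2}
\sum_{q\le2Q}\Bigl|\varphi^*(q)\one_{(n,q)=1}-\sumstar_{r\mods q}\sum_{(\lambda,\beta)}\lambda(r,q)e(n\beta)\Bigr|\ll\frac{Q^{2+\varepsilon}}{K^{1/2}}.
\end{equation}
\end{lemma}

\begin{proof}
As in~\cite{IS}, orthogonality gives, for $(n,q)=1$,
\[
\sumstar_{\chi\mods q}\tau(\overline\chi)\chi(n)=\sum_{\substack{cd=q\\(c,d)=1}}\mu^2(c)\varphi(d)e\Bigl(\frac{n\overline c}d\Bigr).
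\]
Expanding $\varphi(d)/d$ and the condition $(n,d)=1$, we get
\[
b^*(r,q)=\sum_{\substack{cd=q\\(c,d)=1}}\ \sum_{g\mid d,\ l\mid d}\frac{\mu^2(c)\mu(g)\mu(l)}{cg}\sum_{\substack{(n,c)=1\\ l\mid n}}b_ne\Bigl(\frac{nr\overline c}d\Bigr).
\]
When $cgl\le K$, write $e(nr\overline c/d)=e(nr/q)e(-nr\overline d/c)$. Expand the second factor, together with the conditions on $n$, in additive characters modulo $cl$. This produces the pairs $(\lambda,\beta)$, with $k=c^2gl$.

For each $q$ there are $O(Q^\varepsilon)$ other triples $(c,g,l)$. For a fixed triple, the fraction $r\overline c/(d/l)$ is reduced and takes each value modulo $1$ at most $cl$ times. So the additive large sieve bounds the left-hand side of~\eqref{eq:prim1} by
\[
Q^\varepsilon\sum_{\substack{c,g,l\le2Q\\cgl>K}}\frac{cl}{c^2g^2}\Bigl(\frac{Q^2}{Kl}+\frac{Q^2}{c^2l^2}\Bigr)\frac1l\ll\frac{Q^{2+\varepsilon}}K.
\]

For~\eqref{eq:prim2}, take $b$ to be the indicator function of $n$, multiply by $e(-nr/q)$, and sum over $r$. By~\eqref{eq:pair} the complete sum is $\varphi^*(q)\one_{(n,q)=1}$. The omitted triples contribute
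\[
\ll Q^2\sum_{l\mid n}\ \sum_{\substack{c,g\le 2Q\\cgl>K}}\frac1{c^2g[g,l]}\ll Q^{2+\varepsilon}K^{-1/2},
\]
since $[g,l]\ge\sqrt{gl}$.
\end{proof}

We now prove Proposition~\ref{prop:A}. Put $T=Q^{\eta/10}$ and $K=T^{1/20}$. Let $\mathfrak N$ be the set of $x\in[0,1]$ such that $\|dx\|\le T/Q$ for some $d\le Q/T^7$. We claim that
\begin{equation}\label{eq:N}
\int_{\mathfrak N}|\widehat a|^2\ll Q^\varepsilon/T.
\end{equation}
The arcs with $d\le MN/Z$, where $Z=Q/T^2$, are covered by Lemma~\ref{lem:major}. By the large sieve, those with $d\asymp D\ge MN/Z$ contribute $\ll Q^\varepsilon T(D^2+MN)/(DQ)\ll Q^\varepsilon/T$. This proves~\eqref{eq:N}.

By~\eqref{eq:pair}, the average in Proposition~\ref{prop:A} is $\sum_qW(q/Q)\sum^*_r\widehat a(r/q)\overline{b^*(r,q)}$. Fix a pair $(\lambda,\beta)$ from Lemma~\ref{lem:prim}. For intervals $I\subseteq[0,1)$ put
\[
\Lambda(I)=\sum_{\substack{(r,q)=1\\ r/q\in I}}W(q/Q)\overline{\lambda(r,q)}.
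\]
Divide $[0,1)$ into intervals $I$ of equal length $\Delta\asymp T^9/Q^2$. We show that
\begin{equation}\label{eq:equi}
\Lambda(I)=\Delta\Lambda([0,1))+O(k^2\Delta Q^{2+\varepsilon}/T)\qquad\text{if }I\not\subseteq\mathfrak N.
\end{equation}

Choose $x\in I\setminus\mathfrak N$. The points $(q/Q,(r-qx)/(Q\Delta))$ with $r,q\in\Z$ form a lattice of covolume $1/(Q^2\Delta)$. Since $x\notin\mathfrak N$, its non-zero vectors have length at least $\ell:=T/(Q^2\Delta)\asymp T^{-8}$. Remove the condition $(r,q)=1$ by M\"obius inversion over a common divisor $j\ll1/\ell$, and split $(r/j,q/j)$ into classes modulo $k$. After partial summation to remove $W$, we are counting points of a translated lattice in a bounded triangle, with error $O(1+1/(j\ell))$. Hence
\[
\Lambda(I)=c_\lambda Q^2\Delta+O\bigl(k^2\ell^{-1}\log Q+\ell Q^2\Delta\bigr),
\]
where $c_\lambda$ does not depend on $I$. The same count gives $\Lambda([0,1))=c_\lambda Q^2+O(k^2Q\log Q)$, and~\eqref{eq:equi} follows.

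Let $\phi(x)=\widehat a(x)\overline{\widehat b(x+\beta)}$. By Parseval's identity and~\eqref{eq:N},
\[
\int_0^1|\phi|\ll Q^\varepsilon,\qquad \Delta\int_0^1|\phi'|\ll Q^\varepsilon/T,\qquad\int_{\mathfrak N}|\phi|\ll Q^\varepsilon T^{-1/2}.
\]
Each $I$ contains $O(Q^2\Delta)$ of our fractions, and on $I$ the function $\phi$ differs from its mean by at most $\int_I|\phi'|$. Using~\eqref{eq:equi} when $I\not\subseteq\mathfrak N$, and the trivial bound otherwise, we obtain
\[
\sum_qW(q/Q)\sumstar_{r\mods q}\overline{\lambda(r,q)}\phi(r/q)=\Lambda([0,1))\sum_na_n\overline{b_n}e(-n\beta)+O(k^2Q^{2+\varepsilon}T^{-1/2}).
\]
Now sum over $(\lambda,\beta)$ and apply~\eqref{eq:prim1} and~\eqref{eq:prim2}. The total error is $\ll Q^{2+\varepsilon}(K^7T^{-1/2}+K^{-1/2})$, and Proposition~\ref{prop:A} follows.

\section{Proof of Proposition~\ref{prop:B}}

The sum in Proposition~\ref{prop:B} is a multilinear form in Kloosterman fractions, of the kind studied by Duke, Friedlander and Iwaniec~\cite{DFI}. Similar unbalanced sums occur in the sixth moment, where Chandee, Li, Matom\"aki and Radziwi\l\l~\cite{CLMR} treat them by spectral methods. We instead apply the Cauchy--Schwarz inequality and lengthen the resulting non-negative sum so that its dual is very short, a device familiar from~\cite{HB3}. This leads to correlations between neighbouring Farey fractions. We then switch to a smaller modulus, in the spirit of~\cite{CIS}.

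In this section $A\lesssim B$ means $A\ll Q^{C\eta}B$ for an absolute constant $C$. Put
\[
U=M/Q,\quad P=Q^{1-\sigma/2},\quad D_1=Q^{4/5-\sigma},\quad D_0=\frac{M}{D_1Q^{2\eta}},\quad\beta_0=\frac{Q^\eta}M.
\]
Since $H\le UQ^{2\eta}$, we have $HU\le D_1$ and $HQ^{3/5}\le P$. Let $\alpha^0(m)$ and $\omega(h)$ be the coefficients of $\cM$ and $\cH$. For a sequence $\alpha$ we write
\[
\alpha_l(\xi,\beta)=\sum_m\alpha(lm)\xi(m)e(lm\beta),\qquad\alpha_l(\xi)=\alpha_l(\xi,0).
\]
We begin by removing the major arcs from $\alpha^0$.

\begin{lemma}\label{lem:flat}
There is a sequence $\alpha$, supported in $[M/4,3M]$, with $\|\alpha-\alpha^0\|\ll Q^{-\kappa}$ and the following property. Let $lF\le D_1$, $|\beta|\le\beta_0$ and $F,j\ge1$, and let $w$ be supported on $0<|n|\le jFP^{1/10}$. Then
\[
\sum_{f\le F}\ \sumstar_{\xi\mods f}|\alpha_l(\xi,\beta)|^2|w(\xi)|\lesssim\frac{PFj^{1/2}}l\|w\|\qquad\text{and}\qquad|\alpha_l(1,\beta)|^2\ll\frac{Q^{3/5}}l.
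\]
\end{lemma}

\begin{proof}
Let $\phi\ge0$ be a Schwartz function of integral $1$ whose Fourier transform is supported in $[-1/4,1/4]$. Consider the set of points within $2\beta_0$ of a fraction with denominator at most $D_0$, and let $\Theta$ be the convolution of its indicator function with $M\phi(M\,\cdot)$. Then $\Theta$ is a trigonometric polynomial of degree at most $M/4$, and $0\le\Theta\le1$. Define $\widehat\alpha=(1-\Theta)\widehat{\alpha^0}$. The function $\Theta$ is negligible at distance more than $3\beta_0$ from these fractions. So Lemma~\ref{lem:major}, with $Z=D_1$ and $N=1$, gives $\|\alpha-\alpha^0\|\ll Q^{-\kappa}$.

We have $1/(D_0D_1)\ge5\beta_0$. Hence, for reduced $r/d$ with $d\le D_1$, the value $\widehat\alpha(r/d+\beta)$ equals $\one_{d>D_0}\widehat{\alpha^0}(r/d+\beta)$ up to a negligible error. Now
\[
\alpha_l(\xi,\beta)=\frac1{l\tau(\overline\xi)}\sum_{r\mods{lf}}\overline\xi(r)\widehat\alpha\Bigl(\frac r{lf}+\beta\Bigr).
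\]
Sort this sum by $(r,lf)$, which divides $l$. Then use M\"obius inversion and the same identity for $\alpha^0$. Up to a negligible error, we find that
\[
|\alpha_l(\xi,\beta)|^2\ll Q^\varepsilon\one_{lf>D_0}\sum_{l'\mid l}\frac{l'^2}{l^2}|\alpha^0_{l'}(\xi,\beta)|^2.
\]
In particular we may assume that $M/l\le MF/D_0\lesssim D_1F$.

By Mellin inversion, $\sqrt{l'}\alpha^0_{l'}(\xi,\beta)$ is, up to a negligible error, an integral over $|t|\le Q^{2\eta}$ of sums $\cM(\xi,t)$ of length $M/l'$. Lemma~\ref{lem:mixed} therefore bounds the first sum by
\[
\lesssim j^{1/2}\|w\|\max_{l'\mid l}\frac{l'}{l^2}\Bigl(PF+\frac M{l'}P^{1/5}\Bigr)\lesssim\frac{PFj^{1/2}}{l}\|w\|,
\]
since $D_1\le P^{4/5}$. In the same way~\eqref{eq:point} gives $|\alpha_l(1,\beta)|^2\lesssim D_1^{3/4}/l$, which implies the second bound.
\end{proof}

For $p\in\Z$ and $g,q\ge1$ define
\[
G^{(g)}(p,q)=\sum_{\bx\in\Z^2}\omega(gx_1)\alpha\bigl(g(x_1p+x_2q)\bigr)=\sum_{m\equiv hp\mods q}\omega(gh)\alpha(gm).
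\]
Let $G_g$ be the same sum restricted to primitive vectors $\bx$, and put $G=G^{(1)}$. Then $G=\sum_gG_g$ and $G_g=\sum_j\mu(j)G^{(gj)}$. All these functions have period $q$ in $p$, and vanish for $g>2H$. We write $\|G\|^2=\sum_{q\le2Q}\sum_{p\mods q}|G(p,q)|^2$.

\begin{lemma}\label{lem:norm}
We have $\sum_g\|G_g\|\ll Q^{1/2+\varepsilon}$.
\end{lemma}

\begin{proof}
It suffices to bound $\sum_g\|G^{(g)}\|$. For $l\le3M$ put $n_l=1/l+\sum_m|\alpha(lm)|^2$, so that $\sum_ln_l\ll Q^\varepsilon$. We claim that, for $1\le F\le2Q$,
\begin{equation}\label{eq:claim}
\sum_{f\le F}\ \sumstar_{\xi\mods f}|\alpha_l(\xi)|^2|\omega_{l'}(\overline\xi)|^2\ll Q^{1+\varepsilon}F\,\frac{n_l}{l'}.
\end{equation}
If $lF>D_1$, this is the large sieve, because $MH/l\le QF$. Let $lF\le D_1$. For $\xi\ne1$, we use~\eqref{eq:reflect} to bound $l'|\omega_{l'}(\overline\xi)|^2$ in terms of polynomials $|w(\xi)|$ of length $FQ^\varepsilon$ and norm $O(Q^\varepsilon)$. Then the first bound of Lemma~\ref{lem:flat} applies. For $\xi=1$ we use the second bound and $|\omega_{l'}(1)|^2\ll H/l'$. This proves~\eqref{eq:claim}.

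In $\|G^{(g)}\|^2$, sort $p$ by $e_1=(p,q)$ and $h$ by $e_2=(h,q/e_1)$. Orthogonality modulo $q_1=q/(e_1e_2)$ gives
\[
\|G^{(g)}\|^2\ll Q^\varepsilon\sum_{e_1e_2q_1\le2Q}\frac{e_2}{q_1}\sum_{\chi\mods{q_1}}|\alpha_{ge_1e_2}(\chi)|^2|\omega_{ge_2}(\overline\chi)|^2.
\]
Replace $\chi$ by the primitive character $\xi\mods f$ inducing it, and remove the coprimality conditions by M\"obius inversion over $j_1,j_2\mid q_1/f$. Apply~\eqref{eq:claim} to dyadic ranges of $f$, with $l=ge_1e_2j_1$ and $l'=ge_2j_2$. We obtain
\[
\|G^{(g)}\|^2\ll\frac{Q^{1+\varepsilon}}g\sum_{l\equiv0\mods g}n_l.
\]
The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection*{Reduction to neighbouring fractions}
By the large sieve, replacing $\cM(\chi)$ by $\alpha(\chi)$ in Proposition~\ref{prop:B} costs $O(Q^{2-\kappa})$. For primitive $\chi$ we have $\sum^*_rG(\overline r,q)\overline\chi(r)=\alpha(\chi)\cH(\overline\chi)$. We apply~\eqref{eq:pair}, replace $b_n$ by $b_{-n}$, and absorb $\sqrt{q/Q}$ into $W$. Our sum becomes
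\[
Q^{1/2}\sum_qW(q/Q)\sumstar_{r\mods q}G(\overline r,q)\overline{b^*(r,q)}.
\]
Let $K=Q^{\eta/10}$ and $Y=Q^{2-9\eta}$. By Lemmas~\ref{lem:prim} and~\ref{lem:norm} and the Cauchy--Schwarz inequality, this is
\begin{equation}\label{eq:reduce}
\ll Q^{2+\varepsilon}K^{-1/2}+Q^{1/2+\varepsilon}K^3\max_\lambda\sum_g\Sigma_g^{1/2},
\end{equation}
where
\[
\Sigma_g=\sum_{|n|\le Y}\Bigl|\sum_qW(q/Q)\sumstar_{r\mods q}\overline{\lambda(r,q)}G_g(\overline r,q)e(nr/q)\Bigr|^2.
\]

Let $r$ run modulo $kq$, split $(r,q)$ into classes modulo $k$, and remove $\lambda$ by the Cauchy--Schwarz inequality. Then extend the sum to $n\in k^{-1}\Z$ with the factor $\Phi(n/Y)$. Here $\Phi$ is an even Schwartz majorant of $\one_{[-1,1]}$ whose Fourier transform $\widetilde\Phi$ is supported in $[-1,1]$. Poisson summation gives
\begin{equation}\label{eq:pairs}
\Sigma_g\le k^2Y\sum_q\ \sumstar_{r\mods q}\ \sum_{\substack{(r',q')\equiv(r,q)\mods k\\(r',q')=1}}\Omega_c(q,q')G_g(\overline r,q)\overline{G_g(\overline{r'},q')},
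\end{equation}
where $c=rq'-r'q$ and
\[
\Omega_c(q,q')=W(q/Q)\overline{W(q'/Q)}\,\widetilde\Phi\Bigl(\frac{Yc}{qq'}\Bigr).
\]
Thus $|c|\le4Q^{9\eta}$. The terms with $c=0$ contribute $O(\|G_g\|^2)$ to the triple sum.

For $c\ne0$ there is a unique $(s,p)$ with $rp-sq=1$ such that $(r',q')=a(r,q)+c(s,p)$ with $0\le a<|c|$. The conditions on $(r',q')$ become $(a,c)=1$ and $(a,c)\equiv(1,0)\mods k$. For each such $(a,c)$, the vector $(p,q)$ runs over all primitive vectors with $q>0$. Fix $a',c'$ with $aa'-cc'=1$. Then
\[
q'=cp+aq\qquad\text{and}\qquad\overline{r'}\equiv p':=a'p+c'q\mods{q'}.
\]
For each $j\ge2$, the triple sum in~\eqref{eq:pairs} stays non-negative when $W,G_g,Y$ are replaced by $W(j\,\cdot),G_g(j\,\cdot\,,j\,\cdot),Y/j^2$. Adding these sums removes the condition $(p,q)=1$. Hence
\[
\Sigma_g\ll k^2Y\Bigl(\|G_g\|^2+\sum_{0<|c|\le4Q^{9\eta}}\ \sumstar_{0\le a<|c|}|S_{a,c}|\Bigr),\qquad S_{a,c}=\sum_{p,q\in\Z}\Omega_c(q,q')G_g(p,q)\overline{G_g(p',q')}.
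\]

For fixed $q$ the variable $p$ lies in an interval of length $O(Q)$, and the same holds for $q'$ and $p'$. So $S_{a,c}\ll\|G_g\|^2$. We shall prove that
\begin{equation}\label{eq:S}
S_{a,c}\lesssim P/g^2\qquad\text{for }|c|>Q^{3\eta}.
\end{equation}
Granting this, Lemma~\ref{lem:norm} gives $\sum_g\Sigma_g^{1/2}\ll K^2Y^{1/2}Q^{1/2+3\eta+\varepsilon}$. Then~\eqref{eq:reduce} is $O(Q^{2-\eta/20+\varepsilon})$, as required.

\subsection*{Switching the modulus}
We prove~\eqref{eq:S} for $c>0$; the case $c<0$ differs only in signs. Put $U_g=U/g$, $H_g=H/g$ and $D=cU_g^2$. Opening both factors $G_g$, we have
\[
S_{a,c}=\sum_{\bx,\by\ \mathrm{primitive}}\omega(gh)\overline{\omega(gh')}\sum_{p,q}\Omega_c(q,q')\alpha(gm)\overline{\alpha(gm')},
\]
where
\[
h=x_1,\quad h'=ay_1-cy_2,\quad m=x_1p+x_2q,\quad m'=y_1p+y_2q.
\]
Let $d=x_2y_1-x_1y_2$ and $u=cx_2-ax_1$. One checks that
\begin{equation}\label{eq:relations}
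qu=cm-hq',\qquad q'y_1=cm'+h'q,\qquad cd=uy_1+hh',\qquad dq=y_1m-hm'.
\end{equation}
Since $cU_g\ge Q^\eta H_g$, it follows that $u,y_1\asymp cU_g$ and $d\asymp D$. Note that $gD\lesssim U^2\le D_1Q^{-\sigma}$, so Lemma~\ref{lem:flat} will apply below.

By the last and the second relation in~\eqref{eq:relations}, $\Omega_c(q,q')$ is a smooth function of $m,m',h,h',y_1,d$. Its derivatives are bounded once each variable is divided by its size. We separate these six variables by Fourier inversion; frequencies above $Q^\eta$ are negligible.

Choose $\by^*\in\Z^2$ with $y_2^*y_1-y_1^*y_2=1$. The primitive vectors $\bx$ with given $d$ are $\rho\by+d\by^*$ with $(\rho,d)=1$. As $(p,q)$ runs over $\Z^2$, the pair $(m,m')$ runs over the solutions of $m\equiv\rho m'\mods d$. It therefore suffices to show that $S\lesssim P/g^2$, where
\[
S=\frac1H\sum_{\by}c_{\by}\sum_{d\asymp D}c_d\sum_{(\rho,d)=1}v_1\Bigl(\frac{\rho y_1+dy_1^*}{H_g}\Bigr)R(\rho,d)
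\]
and
\[
R(\rho,d)=\sum_{m\equiv\rho m'\mods d}\alpha(gm)e(gm\beta)\overline{\alpha(gm')e(gm'\beta')}.
\]
Here $c_{\by},c_d\ll1$ and $|\beta|,|\beta'|\le\beta_0$. The vector $\by$ is primitive, with $y_1\asymp cU_g$ and $H_g/2<h'<2H_g$. The function $v_1(x)$ is a weight times $e(zx)$ for some $|z|\le Q^\eta$.

Sorting by $s=(m,d)=(m',d)$ and using orthogonality, we get
\begin{equation}\label{eq:R}
R(\rho,d)=\sum_{sfk=d}\frac1{\varphi(fk)}\ \sumstar_{\xi\mods f}\overline\xi(\rho)A_{s,k}(\xi).
\end{equation}
The numbers $A_{s,k}(\xi)$ do not depend on $\rho$, and
\[
A_{s,k}(\xi)\ll Q^\varepsilon\sum_{i\mid k}\bigl(|\alpha_{gsi}(\xi,\beta)|^2+|\alpha_{gsi}(\xi,\beta')|^2\bigr).
\]

\subsection*{The case $H=1$}
Here $g=h=h'=1$. By~\eqref{eq:relations} we have $uy_1=cd-1\neq0$, so each $d$ arises from $O(Q^\varepsilon)$ pairs $(\by,\rho)$. Now~\eqref{eq:R} and Lemma~\ref{lem:flat}, with $w(\xi)=1$, give $S\lesssim P$.

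\subsection*{The case $H\ge Q^{3/10}$}
Here $U/H\le Q^{1/10-\sigma}$. Poisson summation modulo $d$ turns the sum over $\rho$ into
\[
\frac{H_g}{dy_1}\sum_{n\in\Z}\widetilde{v_1}\Bigl(\frac{nH_g}{dy_1}\Bigr)e\Bigl(\frac{ny_1^*}{y_1}\Bigr)\mathcal K(n,d),\qquad\mathcal K(n,d)=\sumstar_{\rho\mods d}R(\rho,d)e\Bigl(\frac{n\rho}d\Bigr),
\]
where $\widetilde{v_1}$ is the Fourier transform. We may truncate at $|n|\le N_0$ for some $N_0\lesssim DU/H$. We then separate $dy_1$ from $n$ by Mellin inversion, at a cost $\lesssim1$. So it suffices to bound
\[
S'=\frac1{gU_g^3}\sum_{d\asymp D}\Bigl|\sum_{|n|\le N_0}\gamma(n)\mathcal K(n,d)\Bigr|,\qquad\gamma(n)=c_n'\sum_{\by}c'_{\by}e\Bigl(\frac{ny_1^*}{y_1}\Bigr),
\]
with bounded coefficients $c_n'$ and $c'_{\by}$. The point is that $\gamma$ does not depend on $d$.

There are $\lesssim U_gH_g$ vectors $\by$. For fixed $y_1$, the coordinate $y_2$ lies in an interval shorter than $y_1$. So the fractions $y_1^*/y_1\equiv-\overline{y_2}/y_1$ are distinct modulo $1$, and the additive large sieve gives
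\begin{equation}\label{eq:gamma}
\sum_{|n|\le N_0}|\gamma(n)|^2\lesssim(N_0+U_g^2)U_gH_g\lesssim U_g^4.
\end{equation}

When $n=0$, only $\xi=1$ in~\eqref{eq:R} contributes. The second bound of Lemma~\ref{lem:flat} gives $\mathcal K(0,d)\ll Q^{3/5+\varepsilon}/g$. Since $\gamma(0)\lesssim U_gH_g$, this term contributes $\lesssim HQ^{3/5}/g^2\le P/g^2$ to $S'$.

For $n\ne0$ we use the evaluation
\[
\sumstar_{\rho\mods d}\overline\xi(\rho)e\Bigl(\frac{n\rho}d\Bigr)=\tau(\overline\xi)\sum_{\substack{ljf=d\\l\mid n}}l\mu(j)\overline\xi(j)\xi(n/l).
\]
Let $w_l$ be the sequence $\gamma(ln)$ with $0<|n|\le N_0/l$. If $d=sfk=ljf$, then $l/k=s/j$. Hence the terms with $n\ne0$ contribute
\[
\ll\frac{Q^\varepsilon}{gU_g^3}\sum_{lj=sk\ll D}\frac sj\sum_{f\asymp F}\frac1{\sqrt f}\ \sumstar_{\xi\mods f}|w_l(\xi)||A_{s,k}(\xi)|,\qquad F=\frac D{lj}.
\]
The length of $w_l$ is $\lesssim jFU/H$, and so it is at most $jFP^{1/10}$. By Lemma~\ref{lem:flat}, the sum over $f$ and $\xi$ is
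\[
\lesssim\frac{P(Fj)^{1/2}}{gs}\|w_l\|\lesssim\frac{PU_g}{gs}\frac{\|w_l\|}{\sqrt l}.
\]
Finally, the Cauchy--Schwarz inequality, the divisor bound and~\eqref{eq:gamma} give $\sum_l\|w_l\|/\sqrt l\lesssim U_g^2$. Therefore $S'\lesssim P/g^2$. This proves~\eqref{eq:S}, and completes the proof of Proposition~\ref{prop:B}.

\end{document}
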